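\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\let\ve=\varepsilon
\let\vp=\varphi
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\adj}{\operatorname{adj}}
\def\msum{\mathop{\sum\nolimits^*}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Quadratic congruences at and below the square root]
{Quadratic congruences at and below the square root of the modulus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cochrane proved that a quadratic form in four or more variables has a nontrivial zero modulo $q$ of size $O(q^{1/2})$ when $q$ is a prime or a product of two primes. We prove this best possible bound for every modulus in five or more variables, and show that a square-free modulus allows a power saving unless the form has a small nonzero multiple modulo $q$. We also obtain an asymptotic formula for quadratic congruences in boxes of arbitrary position and of side smaller than $q^{1/2}$. The main tool is a sharp mean value estimate for quadratic Weyl sums which is uniform in the coefficients. It comes from a Margulis inequality in which multiplication by ratios of primes replaces a continuous flow.
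\end{abstract}
\maketitle

\section{Introduction}
A basic question about a polynomial congruence is how small its solutions can be. For a quadratic form $Q\in\Z[x_1,\dots,x_n]$ and an integer $q\ge1$, put
\[
m_q(Q)=\min\{|x|:\ x\in\Z^n\setminus\{0\},\ Q(x)\equiv0\pmod q\},
\]
where $|x|$ is the Euclidean norm. The form $x_1^2+\dots+x_n^2$ has $m_q(Q)\ge q^{1/2}$. In the other direction, Schinzel, Schlickewei, and Schmidt \cite{SSS80} proved by the geometry of numbers that
\begin{equation}\label{eqSSS}
m_q(Q)\ll q^{\frac12+\frac1{2n}}\qquad(n\text{ odd}).
\end{equation}

For a prime modulus $p$ and $n\ge4$, Heath-Brown \cite{HB85} obtained $m_p(Q)\ll p^{1/2}\log p$. Cochrane \cite{Coc91} removed the logarithm, and later \cite{Coc95} extended the bound
\begin{equation}\label{eqCochrane}
m_q(Q)\ll q^{\frac12}
\end{equation}
to products of two primes.

For general moduli, Heath-Brown \cite{HB91} lowered the exponent to $\frac8{13}+\ve$ for $n=4$ and to $\frac12+O(n^{-2})$ for large $n$. He conjectured that $\frac12+\ve$ is admissible for $n\ge4$; see \cite{HB16}. To our knowledge, \eqref{eqCochrane} has not been proved for all $q$ in any fixed number of variables. Even for prime moduli, these results do not say which forms actually need a zero as large as $q^{1/2}$.

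We answer both questions for $n\ge5$. The relevant invariant is the \emph{height of $Q$ modulo $q$},
\[
h_q(Q)=\min\{\|Q_0\|:\ Q_0\ne0,\ Q_0\equiv bQ\pmod q\text{ for some }b\in\Z\}.
\]
Here $Q_0$ runs over integral quadratic forms, and $\|Q_0\|$ is the largest absolute value of a coefficient. One always has $1\le h_q(Q)\le q$.

\begin{theorem}\label{thmmain}
Let $n\ge5$. There is a $\delta=\delta(n)>0$ such that, for every integral quadratic form $Q$ in $n$ variables and every $q=q_0s^2$ with $q_0$ square-free,
\begin{equation}\label{eqmain}
m_q(Q)\ll q^{\frac12}\,h_{q_0}(Q)^{-\delta}.
\end{equation}
The implied constant depends only on $n$. In particular, \eqref{eqCochrane} holds for all moduli.
\end{theorem}

For prime moduli this identifies the extremal forms. In many variables it also gives the exact constant in Cochrane's theorem.

\begin{corollary}\label{cormain}
{\rm(i)} Let $n\ge5$ and $c>0$. There is a finite set $\mathcal F$ of positive definite integral forms with the following property: if $p$ is prime and $m_p(Q)>cp^{1/2}$, then $Q$ is congruent modulo $p$ to a multiple of a member of $\mathcal F$.

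{\rm(ii)} There are absolute constants $n_0,p_0$ such that $\max_Qm_p(Q)=p^{1/2}$ for all $n\ge n_0$ and all primes $p\ge p_0$.
\end{corollary}

\begin{remark}
A positive definite form satisfies $m_q(Q)\gg(q/\|Q\|)^{1/2}$, so \eqref{eqmain} is best possible apart from the value of $\delta$. No assumption is made on the determinant of $Q$. For $n=4$ our argument reaches only $q^{1/2+\ve}$ (Proposition \ref{profour}), and we do not prove \eqref{eqmain} in that case.
\end{remark}

The proof reduces to estimating the sums
\[
S(a/q)=\sum_{x\in\Z^n}w(x/H)\,e\big(aQ(x)/q\big)
\]
on average over $a$, where $w$ is a smooth weight. When $Q$ is nonsingular modulo $q$ and $1\le H\le q$, we shall prove
\begin{equation}\label{eqHua}
\msum_{a\,(\mathrm{mod}\ q)}|S(a/q)|^{\frac4n}\ll q^{1+\ve}H^2
\end{equation}
uniformly in $Q$. For a diagonal form, this follows from H\"older's inequality and the fourth moment of a one-dimensional sum. A general form cannot be diagonalized modulo $q$ without destroying the box.

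There is an archimedean model for \eqref{eqHua}. G\"otze \cite{Got04}, and Buterus, G\"otze, Hille, and Margulis \cite{BGHM22}, bound a theta sum by the number of short vectors in a $2n$-dimensional symplectic lattice, and then average over a real frequency. The second paper does this with a system of integral inequalities of the kind introduced by Eskin, Margulis, and Mozes \cite{EMM98}. We use the same lattices and the same kind of inequality.

The first obstacle is that the coefficients of $Q$ are as large as $q$. The lattices attached to $a$ and $a+1$ are therefore far apart, and the sum over $a$ cannot be compared with an integral. We use instead the substitutions $a\mapsto a\ell_2\overline{\ell_1}$ with small primes $\ell_1,\ell_2$. They permute the reduced residues and replace each lattice by a commensurable one. Such multiplicative invariance has been used for rational points on horocycles by Einsiedler, Luethi, and Shah \cite{ELS21}. Here it expands, on average, every sublattice outside an explicit family.

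The second obstacle is the factor $q^\ve$ in \eqref{eqHua}, which matters when the height is small. In that case we lift the congruence to an equation $R(x)=kd$ over $\Z$. We then show that the multiplier $k$ forced by the local conditions costs less than is gained from the size of $R$.

\subsection{The asymptotic formula}
The same estimate counts solutions of inhomogeneous congruences. Let $F\in\Z[x_1,\dots,x_n]$ be a quadratic polynomial with quadratic part $Q(x)=\frac12x\cdot Ax$, where $A$ is symmetric, and put
\[
\mathfrak S=q^{1-n}\,\#\{x\ (\mathrm{mod}\ q):\ F(x)\equiv0\pmod q\}.
\]

\begin{theorem}\label{thmasym}
Let $n\ge4$, $(\det A,q)=1$, and $1\le H\le q$. Then $\mathfrak S\ge\vp(q)/q$, and for $w\in C_c^\infty(\R^n)$ we have
\[
\sum_{F(x)\equiv0\,(\mathrm{mod}\ q)}w\Big(\frac xH\Big)
=\mathfrak S\,\widehat w(0)\frac{H^n}q
+O\bigg(q^\ve H^{n-2}\Big(\frac1H+\frac q{H^2h_q(Q)}\Big)^{\frac12-\frac2n}\bigg)
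\]
uniformly in $F$.
\end{theorem}

Since the lower order terms of $F$ are arbitrary, the box may be centered at any integer point. The formula is an asymptotic whenever $H\ge q^{1/2+\ve}$. If $n\ge5$ and $h_q(Q)\ge q^{3/5}$, it remains one for
\[
H\ge q^{\frac{2n}{5n-4}+\ve}.
\]
This exponent is $\frac{10}{21}$ for $n=5$ and tends to $\frac25$. For prime $q$, the condition on the height holds for almost all forms.

\subsection{Notation}
We write $e(x)=e^{2\pi ix}$, and $\widehat w$ is the Fourier transform of $w$. A star on a sum restricts it to reduced residues, and $\overline\ell$ is a multiplicative inverse. The letter $\ve$ stands for a small positive number, not always the same one. Implied constants may depend on $n$, $w$, $\ve$, and an auxiliary exponent $\eta$, but never on the form, the lattice, or the modulus.

\section{Background and auxiliary lemmas}
\subsection{Geometry of numbers}
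Let $L$ be a lattice in a Euclidean space, with dual $L^*$ and successive minima $\lambda_i$. A subspace $E$ is \emph{rational} if $L\cap E$ spans it. We then write $\cov_L(E)$ for the covolume of $L\cap E$ in $E$, with $\cov_L(0)=1$, and set
\[
\alpha(L)=\max_E\ \cov_L(E)^{-1}.
\]
We shall use the following standard facts; see \cite{Cas59} and \cite[Section 5]{EMM98}.

\begin{lemma}\label{lemgn}
{\rm(i)} For rational subspaces $E,E'$, we have
\[
\cov_L(E\cap E')\cov_L(E+E')\le\cov_L(E)\cov_L(E').
\]

{\rm(ii)} We have $\cov_{L^*}(E^\perp)=\cov_L(E)/\det L$.

{\rm(iii)} There is a basis $(b_i)$ of $L$, called reduced, with $|\sum x_ib_i|\asymp\sum|x_i|\lambda_i$ for all real $x_i$.

{\rm(iv)} We have $\alpha(L)\asymp\prod_i\max(1,\lambda_i^{-1})$, and every ball of radius $1$ contains $O(\alpha(L))$ points of $L$.
\end{lemma}

\subsection{Quadratic forms over finite fields}
\begin{lemma}\label{lemff}
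Let $p$ be odd, and let $Q$ be a quadratic form of rank $\rho$ on $\F_p^n$.

{\rm(i)} If $\rho\le3$, then $Q$ vanishes on a subspace of codimension at most $2$.

{\rm(ii)} The equation $Q(x)=c$ has a solution with $\nabla Q(x)\ne0$ if $\rho\ge3$, or if $\rho=2$ and $c\ne0$.

{\rm(iii)} If $\rho\ge3$ and $p\ge5$, then any quadratic form $R$ vanishing at all zeros of $Q$ is a multiple of $Q$.
\end{lemma}
\begin{proof}
A nondegenerate ternary form is isotropic, and a nondegenerate binary form represents every nonzero element. This gives (i) and (ii). For (iii), choose coordinates in which $Q=x_1x_2-Q'(y)$ with $Q'\ne0$. The polynomial $R(1,Q'(y),y)$ has degree at most $4<p$ and vanishes on $\F_p^{n-2}$, so it is zero. Hence the quadratic polynomial $x_2-Q'(y)$ divides $R(1,x_2,y)$, and the quotient is constant.
\end{proof}

\subsection{Weyl sums and their lattices}\label{secsetting}
We need lattices other than $\Z^n$, so we fix the following setting. Let $Z\ge2$ and $1\le H\le Z$. Let $\Lambda\subset\R^n$ be a lattice with $\lambda_1(\Lambda)\ge1$ and $\det\Lambda\le Z$. Let $F$ be the sum of a quadratic form $Q(x)=\frac12x\cdot Ax$, a linear form, and a constant, each integer-valued on $\Lambda$. Then $A\Lambda\subset\Lambda^*$. For a rational subspace $V$, put
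\[
X_V=H^{\dim V}/\cov_\Lambda(V),\qquad X=X_{\R^n}=H^n/\det\Lambda.
\]
For $d\le Z$ and $(a,d)=1$, define
\[
S(a/d)=\sum_{x\in\Lambda}w\Big(\frac xH\Big)e\Big(\frac{aF(x)}d\Big),\qquad
G(a/d)=\frac1{d^n}\sum_{x\in\Lambda/d\Lambda}e\Big(\frac{aF(x)}d\Big).
\]
We equip $\R^n\times\R^n$ with the norm $(H^{-2}|v|^2+H^2|z|^2)^{1/2}$, and consider the lattice
\[
L_{a/d}=\Big\{(v,z):\ v\in\Lambda,\ z\in\Lambda^*+\frac adAv\Big\}.
\]
All these lattices have the same rational subspaces. Their nonzero vectors have norm $\gg Z^{-1}$, so that $\alpha(L_{a/d})\le Z^{O(1)}$. Finally, for rational $V,U\subset\R^n$, let $I_d(V,U)$ be the index in $\Lambda\cap V$ of
\begin{equation}\label{eqI}
\{v\in\Lambda\cap V:\ u\cdot Av\equiv0\pmod d\ \text{ for all }u\in\Lambda\cap U\}.
\end{equation}
A matrix and its transpose have images of equal size modulo $d$, so $I_d(V,U)=I_d(U,V)$.

\begin{lemma}\label{lemWeyl}
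We have
\[
X^{-1}|S(a/d)|+|G(a/d)|\ll\big(\alpha(L_{a/d})/X\big)^{\frac12}.
\]
\end{lemma}
\begin{proof}
Squaring and applying Poisson summation to the inner sum gives
\begin{align*}
|S(a/d)|^2&\le\sum_{v\in\Lambda}\bigg|\sum_{x\in\Lambda}w\Big(\frac{x+v}H\Big)\overline{w\Big(\frac xH\Big)}\,e\Big(\frac ad\,x\cdot Av\Big)\bigg|\\
&\ll X\sum_{\substack{(v,z)\in L_{a/d}\\ |v|\ll H}}(1+H|z|)^{-n-1}\ll X\alpha(L_{a/d})
\end{align*}
by Lemma \ref{lemgn}(iv). In the same way, $|G(a/d)|^2\le I_d(\R^n,\R^n)^{-1}$. The subspace $\R^n\times0$ has covolume $I_d(\R^n,\R^n)/X$, which gives the bound for $G$.
\end{proof}

\subsection{Representation by a definite form}
We need the classical theorem on quinary forms with polynomial dependence on all the data. Much sharper results of this type, without the side conditions, are due to Browning and Dietmann \cite{BD08}. We follow the usual treatment in \cite{Dav05}.

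\begin{lemma}\label{lemrep}
There is an absolute constant $C$ with the following property. Let $M\ge2$, and let $R$ be a positive definite integral form in five variables with $\|R\|\le M$. Let $t\le M$ be square-free, $x_0\in\Z^5$, and $\xi\in\R^5$ with $R(\xi)=1$. Let $N\ge M^C$ be an integer. Suppose that for every prime $p$ there is an $x\in x_0+t\Z_p^5$ with $R(x)=N$ and $\nabla R(x)\not\equiv0\pmod{p^2}$. Then there is an $x\in x_0+t\Z^5$ with
\[
R(x)=N,\qquad|x-\sqrt N\xi|\le\sqrt N/M.
\]
\end{lemma}
\begin{proof}
We use $\lesssim$ for an inequality up to a factor $M^{O(1)}$. Put $P=\sqrt N$ and $W(x)=w_0(M(x-\xi))$. Here $w_0\ge0$ is a fixed smooth function, supported in the unit ball and equal to $1$ near the origin. Let
\[
T(\theta)=\sum_{x\equiv x_0\,(\mathrm{mod}\ t)}W(x/P)\,e(\theta R(x)).
\]
We difference as in Lemma \ref{lemWeyl}, and use that the Hessian of $R$ is injective. If $(a,s)=1$ and $|\theta-a/s|\le s^{-2}$, this gives
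\[
|T(\theta)|^2\lesssim P^5\Big(\sum_{|u|\lesssim P}\big(1+P\operatorname{dist}(\theta u,\Z)\big)^{-2}\Big)^5
\lesssim P^{10}\Big(\frac1s+\frac1P+\frac s{P^2}\Big)^5.
\]
For $1\le Y\le P$, let $\mathfrak M(Y)$ be the set of $\theta\in\R/\Z$ with $|s\theta-a|\le Y/P^2$ for some $s\le Y$. It has measure $O(Y^2/P^2)$. By Dirichlet's theorem, $\mathfrak M(P)=\R/\Z$, and $|T(\theta)|\lesssim P^5Y^{-5/2}$ outside $\mathfrak M(Y)$. A dyadic summation shows that the integral of $|T|$ outside $\mathfrak M(Y)$ is $\lesssim P^3Y^{-1/2}$.

Take $Y=P^{1/10}$. On $\mathfrak M(Y)$ we split into residue classes and compare each with an integral, obtaining
\[
T(a/s+\beta)=t^{-5}P^5\,\mathcal G(a/s)\,J(P^2\beta)+O(M^{O(1)}P^4Y).
\]
Here $\mathcal G(a/s)$ is the mean of $e(aR(x_0+ty)/s)$ over $y$ modulo $s$, and $J(\gamma)=\int W(x)e(\gamma R(x))\,dx$. They satisfy $|\mathcal G(a/s)|\lesssim s^{-5/2}$ and $|J(\gamma)|\lesssim(1+|\gamma|)^{-5/2}$. Completing the sum over $s$ and the integral over $\beta$, we find
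\[
\int_0^1T(\theta)e(-N\theta)\,d\theta=t^{-5}P^3\sigma_\infty\prod_p\sigma_p+O\big(M^{O(1)}P^{3-\frac1{20}}\big),
\]
where $\sigma_\infty=\int_{R=1}W\,|\nabla R|^{-1}dS$, and $\sigma_p$ is the $p$-adic density of $R(x_0+ty)=N$.

The eigenvalues of $R$ lie between $M^{-O(1)}$ and $O(M)$, so $\sigma_\infty\ge M^{-O(1)}$. Hensel's lemma and the hypothesis give $\sigma_p\ge p^{-10}$ for every $p$. Moreover $\sigma_p=1+O(p^{-3/2})$ unless $p$ divides $2t$ or the Hessian determinant. Thus $\prod_p\sigma_p\ge M^{-O(1)}$, and the integral is positive once $C$ is large enough.
\end{proof}

\section{Sketch of the proof}\label{secsketch}
In the setting of Section \ref{secsetting}, let $q\le Z$ and
\[
\mathcal N=\sum_{\substack{x\in\Lambda\\F(x)\equiv0\,(\mathrm{mod}\ q)}}w\Big(\frac xH\Big)
=\frac1q\sum_{d\mid q}\ \msum_{a\,(\mathrm{mod}\ d)}S(a/d).
\]
The corresponding density on $\Lambda/q\Lambda$ is $\mathfrak S=\sum_{d\mid q}\sum_a^*G(a/d)$. Suppose that $D>0$ satisfies
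\begin{equation}\label{eqD}
H|y|\ge DZ^\ve\qquad\text{for all nonzero }y\in\Lambda^*.
\end{equation}
For $d\le D$, Poisson summation over the classes modulo $d\Lambda$ gives $S(a/d)=X\widehat w(0)G(a/d)$, up to an arbitrary negative power of $Z$. Therefore
\begin{equation}\label{eqN}
\mathcal N=\frac Xq\bigg(\mathfrak S\,\widehat w(0)+O\Big(Z^{-n}+\sum_{d\mid q,\ d>D}\mathcal E(d)\Big)\bigg),
\end{equation}
where
\[
\mathcal E(d)=\msum_{a\,(\mathrm{mod}\ d)}\big(X^{-1}|S(a/d)|+|G(a/d)|\big).
\]

Call a rational subspace of $\R^n\times\R^n$ \emph{split} if it has the form $V\times U^\perp$. Its covolume turns out not to depend on $a$. We put
\[
\alpha_0(d)=\max_{E\text{ split}}\cov_{L_{a/d}}(E)^{-1},\qquad
\alpha_\infty(d)=\max_{(a,d)=1}\alpha(L_{a/d}).
\]
Clearly $\alpha(L_{a/d})\ge\alpha_0(d)\ge1$. The main estimate says that the first inequality is nearly an equality on average.

\begin{theorem}\label{thmmean}
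We have
\[
\frac1{\vp(d)}\msum_{a\,(\mathrm{mod}\ d)}\alpha(L_{a/d})^{\frac2n}\ll Z^\ve\alpha_0(d)^{\frac2n}.
\]
\end{theorem}

Together with Lemma \ref{lemWeyl}, this gives for $n\ge4$
\begin{equation}\label{eqE}
\mathcal E(d)\ll Z^\ve d\,\Big(\frac{\alpha_0(d)}X\Big)^{\frac2n}\Big(\frac{\alpha_\infty(d)}X\Big)^{\frac12-\frac2n}.
\end{equation}

We prove Theorem \ref{thmmean} in Section \ref{secmean}. In Section \ref{secasym} we bound $\alpha_\infty(d)$ in terms of the height and deduce Theorem \ref{thmasym}. For a singular form, $\alpha_0(d)$ may be large. We show in Section \ref{seclarge} that this itself produces a small zero, which yields \eqref{eqmain} up to a factor $q^\ve$. Section \ref{secsmall} treats forms of small height, and Section \ref{secend} combines the two cases.

\section{The mean value estimate}\label{secmean}
Throughout this section $d$ is fixed, and we abbreviate $L_a=L_{a/d}$ and $\cov_a=\cov_{L_a}$.

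\subsection{Split subspaces}
\begin{lemma}\label{lemsplit}
We have $\cov_a(V\times U^\perp)=XI_d(V,U)/(X_VX_U)$, and
\begin{equation}\label{eqalpha0}
\alpha_0(d)=\max_{V\subset U}\frac{X_VX_U}{X\,I_d(V,U)}.
\end{equation}
\end{lemma}
\begin{proof}
Let $E=V\times U^\perp$, and project $L_a\cap E$ to the first factor. The kernel is $0\times(\Lambda^*\cap U^\perp)$, whose covolume is $X/X_U$ by Lemma \ref{lemgn}(ii). The image consists of the $v\in\Lambda\cap V$ with $\frac adAv\in\Lambda^*+U^\perp$. This is the lattice \eqref{eqI}, whose covolume is $I_d(V,U)/X_V$. The first assertion follows.

In particular, $E'=U\times V^\perp$ has the same covolume as $E$. For the same reason, the two subspaces
\[
E\cap E'=(V\cap U)\times(V+U)^\perp,\qquad E+E'=(V+U)\times(V\cap U)^\perp
\]
have equal covolumes. Lemma \ref{lemgn}(i) now gives $\cov_a(E\cap E')\le\cov_a(E)$. Hence the maximum may be restricted to $V\subset U$.
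\end{proof}

\subsection{Multiplication by a ratio of primes}
Fix a small $\ve>0$, and put $T=Z^\ve$ and $\beta=\frac2n-\ve$. Theorem \ref{thmmean} is trivial for bounded $Z$, so we suppose that $Z$ is large. Let $\mathbb E$ denote the average over pairs of distinct primes $\ell_1,\ell_2\in[T,2T]$ not dividing $d$. There are $\asymp T/\log T$ such primes. Given a pair, write
\[
g(v,z)=(\ell_1v,\ell_2z),\qquad a'\equiv a\ell_2\overline{\ell_1}\pmod d.
\]

\begin{lemma}\label{lemstep}
Let $E$ be a rational subspace, and put $K=(4T)^{2n}$. Then
\begin{equation}\label{eqdist}
K^{-1}\cov_a(E)\le\cov_{a'}(gE)\le K\cov_a(E).
\end{equation}
If $E$ is not split and $\cov_a(E)\le K^2$, then
\begin{equation}\label{eqcontract}
\mathbb E\,\cov_{a'}(gE)^{-\beta}\le\frac1{4n+2}\cov_a(E)^{-\beta}.
\end{equation}
\end{lemma}
\begin{proof}
Since $a'\ell_1\equiv a\ell_2\pmod d$ and $A\Lambda\subset\Lambda^*$, we have $gL_a\subset L_{a'}$. Exchanging the two primes gives $\ell_1\ell_2g^{-1}L_{a'}\subset L_a$. Thus
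\[
\Gamma=(g^{-1}L_{a'}\cap E)/(L_a\cap E)
\]
is a finite group killed by $\ell_1\ell_2$. Let $r=\dim E$. The map $g$ multiplies all lengths by a factor between $T$ and $2T$, so
\begin{equation}\label{eqratio}
\frac{T^r}{|\Gamma|}\le\frac{\cov_{a'}(gE)}{\cov_a(E)}\le\frac{(2T)^r}{|\Gamma|}.
\end{equation}
As $1\le|\Gamma|\le(4T^2)^r$, this proves \eqref{eqdist}.

To estimate $|\Gamma|$ more closely, consider the homomorphisms
\[
\pi_1:L_a\cap E\to\Lambda,\ (v,z)\mapsto v,\qquad
\pi_2:L_a\cap E\to\Lambda^*,\ (v,z)\mapsto dz.
\]
Let $\rho_i$ be the rank of $\pi_i$, and $\rho_i(\ell)$ its rank modulo a prime $\ell$. An $\ell_1$-torsion element of $\Gamma$ has the form $(v,z)/\ell_1$, where $(v,z)\in L_a\cap E$ and $(v,\ell_2z/\ell_1)\in L_{a'}$. The last condition forces $dz\in\ell_1\Lambda^*$. Likewise, an $\ell_2$-torsion element has the form $(v,z)/\ell_2$ with $v\in\ell_2\Lambda$. Hence
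\[
|\Gamma|\le\ell_1^{\,r-\rho_2(\ell_1)}\ell_2^{\,r-\rho_1(\ell_2)},
\]
and \eqref{eqratio} gives
\begin{equation}\label{eqgrowth}
\cov_{a'}(gE)\gg T^{\rho_1(\ell_2)+\rho_2(\ell_1)-r}\cov_a(E).
\end{equation}

Put $s=\rho_1+\rho_2-r$. The space $E$ lies in the product of its two projections, and equals it only when $E$ is split. Thus $s\ge1$ in our case. Also $s\le\rho_1\le n$.

We claim that $\rho_i(\ell)\ge\rho_i-s$ for every prime $\ell\nmid d$. Write $E\cap(\R^n\times0)=V_0\times0$, so that $\dim V_0=r-\rho_2=\rho_1-s$. The image of $\pi_1$ contains $d(\Lambda\cap V_0)$, and $\Lambda\cap V_0$ is primitive in $\Lambda$. This proves the claim for $i=1$. Similarly, if $E\cap(0\times\R^n)=0\times W_0$, then $\dim W_0=\rho_2-s$, and the image of $\pi_2$ contains $d(\Lambda^*\cap W_0)$. This proves it for $i=2$.

Call $\ell$ \emph{exceptional} if $\rho_i(\ell)<\rho_i$ for some $i$. Since $\cov_a(E)\le K^2$, the matrices of $\pi_1,\pi_2$ with respect to reduced bases have entries of size at most $Z^{O(1)}$. An exceptional prime divides one of two fixed nonzero minors. Hence there are $O_\ve(1)$ exceptional primes in $[T,2T]$.

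The exponent in \eqref{eqgrowth} is at least $s$, $0$, or $-s$, according as none, one, or both of $\ell_1,\ell_2$ are exceptional. Therefore
\[
\mathbb E\,\cov_{a'}(gE)^{-\beta}\ll\Big(T^{-\beta}+\frac{\log T}T+\frac{(\log T)^2}{T^2}\,T^{n\beta}\Big)\cov_a(E)^{-\beta}.
\]
Since $n\beta<2$, the factor in brackets tends to zero with $1/Z$, and \eqref{eqcontract} follows.
\end{proof}

\subsection{Proof of Theorem \ref{thmmean}}
We weight the dimensions by a strictly concave function, as in \cite{EMM98}. For $\dim E=r$, put
\[
\phi_a(E)=K^{-3r(2n-r)}\cov_a(E)^{-1},\qquad f(a)=\max_E\phi_a(E)\ge1.
\]
Call $E$ \emph{leading} for $a$ if $\phi_a(E)\ge K^{-2}f(a)$. A leading subspace has $\cov_a(E)\le K^2$.

There is at most one leading subspace of each dimension. Indeed, suppose that $E\ne E'$ are leading of dimension $r$, and let $j=r-\dim(E\cap E')\ge1$. Then Lemma \ref{lemgn}(i) gives
\[
\phi_a(E\cap E')\,\phi_a(E+E')\ge K^{6j^2}\phi_a(E)\phi_a(E')\ge K^2f(a)^2,
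\]
which is impossible.

If the maximum defining $f(a')$ is attained at $gE$, then two applications of \eqref{eqdist} give $\phi_a(E)\ge K^{-1}f(a')\ge K^{-2}f(a)$. Consequently,
\[
f(a')^\beta\le\sum_{E\text{ leading for }a}\phi_{a'}(gE)^\beta,
\]
and the sum has at most $2n+1$ terms. For split $E$ we have $gE=E$ and $\phi_{a'}(E)\le\alpha_0(d)$. For the other terms we use \eqref{eqcontract}. This gives
\[
\mathbb E\,f(a\ell_2\overline{\ell_1})^\beta\le\tfrac12f(a)^\beta+(2n+1)\alpha_0(d)^\beta.
\]
Now average over the reduced residues $a$. Multiplication by $\ell_2\overline{\ell_1}$ permutes them, so the mean of $f^\beta$ is at most $(4n+2)\alpha_0(d)^\beta$. Finally, $\alpha(L_a)\le K^{3n^2}f(a)$ and $\alpha(L_a)\le Z^{O(1)}$, so that $\alpha(L_a)^{2/n}\ll Z^{O(\ve)}f(a)^\beta$. The theorem follows.\qed

\section{The asymptotic formula}\label{secasym}
In this section $\Lambda=\Z^n$, so that $X=H^n$.

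\subsection{Large values}
\begin{lemma}\label{lemlarge}
Let $d\mid q$, and suppose that no prime factor of $d$ divides all entries of $A$. Then
\[
\frac{\alpha_\infty(d)}{H^n}\ll\min\Big(1,\ \frac1H+\frac1d+\frac q{H^2h_q(Q)}\Big).
\]
\end{lemma}
\begin{proof}
Let $\lambda_i$ be the successive minima of $L=L_{a/d}$. We have $\lambda_1\ge1/H$. As $A$ is symmetric, the symplectic form $v\cdot z'-v'\cdot z$ is integer-valued on $L$. It is bounded by the product of the norms, so the vectors of norm less than $1$ span an isotropic subspace. Thus $\lambda_{n+1}\ge1$, and Lemma \ref{lemgn}(iv) gives $\alpha(L)\ll H^n$. If $\lambda_n\ge1$, it gives $\alpha(L)\ll H^{n-1}$, which suffices.

Suppose that $\lambda_n<1$. Put $\mu_i=H\lambda_i\ge1$ and $\Pi=\mu_1\cdots\mu_n$, so that $\alpha(L)\asymp H^n/\Pi$. We may assume that $\Pi<H/(2n)$. There are linearly independent vectors $(v_i,z_i)\in L$, $1\le i\le n$, with
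\[
|v_i|\le\mu_i,\qquad|z_i|\le\mu_i/H^2.
\]
The $v_i$ are linearly independent. Otherwise Cramer's rule gives a nontrivial integer relation $\sum c_iv_i=0$ with $|c_i|\le\Pi/\mu_i$. Then $\sum c_iz_i$ is a nonzero integer vector of length at most $n\Pi/H^2<1$.

Let $\mathbf V,\mathbf Z$ be the matrices with columns $v_i,z_i$. The matrix $\mathbf Z-\frac adA\mathbf V$ is integral. Hence $\mathbf C=q\,\mathbf Z\adj(\mathbf V)$ is integral, and
\[
\mathbf C\equiv bA\pmod q,\qquad b=\frac qd\,a\det\mathbf V.
\]
The entries of $\mathbf C$ have size at most $nq\Pi/H^2<q/2$, so $\mathbf C$ is symmetric. If $\mathbf C\ne0$, then $x\cdot\mathbf Cx$ is a nonzero form congruent to $2bQ$, and $h_q(Q)\ll q\Pi/H^2$. If $\mathbf C=0$, then $d\mid\det\mathbf V$, and $\Pi\ge d$. Either case gives the required bound.
\end{proof}

\subsection{Proof of Theorem \ref{thmasym}}
Take $Z=2q$, and let $d\mid q$. Let $V,U$ be rational subspaces of dimensions $i,j$. Since $A$ is invertible modulo $d$, exactly $d^{n-j}$ classes $v$ modulo $d$ satisfy $u\cdot Av\equiv0$ for all $u\in\Z^n\cap U$. Hence $I_d(V,U)\ge\max(1,d^{i+j-n})$. As $X_V\le H^i$ and $X_U\le H^j$, Lemma \ref{lemsplit} gives
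\[
\alpha_0(d)\le\max(1,H/d)^n.
\]
With $d=q$, Lemma \ref{lemWeyl} and Theorem \ref{thmmean} now prove \eqref{eqHua}.

The choice $D=HZ^{-\ve}$ satisfies \eqref{eqD}. For $d>D$, the estimate \eqref{eqE} and Lemma \ref{lemlarge} give
\[
\mathcal E(d)\ll q^\ve\frac q{H^2}\Big(\frac1H+\frac q{H^2h_q(Q)}\Big)^{\frac12-\frac2n}.
\]
Inserting this in \eqref{eqN}, we obtain the asymptotic formula.

For $p\mid q$ we have $|G(a/p)|\le p^{-n/2}$. Thus $F$ has at least $p^{n-1}-(p-1)p^{n/2-1}$ zeros modulo $p$. At most one of them is singular, so at least $p^{n-1}(1-1/p)$ are nonsingular. Hensel's lemma gives $\mathfrak S\ge\vp(q)/q$.\qed

\section{Forms of large height}\label{seclarge}
In this section $F=Q$, and $w\ge0$ is a fixed nonzero smooth function supported in the unit ball. The letter $r$ denotes a square-free modulus coprime to $6$. We say that $(\Lambda,H,r)$ is \emph{empty} if no $x\in\Lambda$ with $0<|x|\le H$ satisfies $Q(x)\equiv0\pmod r$. In that case $\mathcal N=w(0)$.

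If $Q$ has rank at least $4$ on $\Lambda/p\Lambda$ for all $p\mid r$, then $|G(a/p)|\le p^{-2}$, and therefore
\begin{equation}\label{eqS}
\mathfrak S\ge\vp(r)/r.
\end{equation}

\subsection{Sublattices of rank at most four}
\begin{proposition}\label{profour}
Let $n\le4$, $\lambda_1(\Lambda)\ge1$, and $H\ge1$. If $(\Lambda,H,r)$ is empty, then
\[
X\ll r^2(rH)^\ve.
\]
\end{proposition}

For $n\le3$, Lemma \ref{lemff}(i) gives a sublattice of index at most $r^2$ on which $Q\equiv0\pmod r$. The proposition then follows from Minkowski's theorem. The next lemma will be used first for $n=4$, and then for $n=5$.

\begin{lemma}\label{lemempty}
Let $n\in\{4,5\}$, and assume Proposition \ref{profour} in dimensions less than $n$. In the setting of Section \ref{secsetting}, let $r\le Z$ and suppose that $(\Lambda,H,r)$ is empty. Suppose also that $Q$ has rank at least $4$ modulo each $p\mid r$, and that $Y=X/r^2\ge1$. Then $H|y|\gg YZ^{-\ve}$ for all nonzero $y\in\Lambda^*$, and
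\[
\frac{\alpha_0(d)}X\ll Z^\ve\Big(\frac1{d^4}+\frac1{d^2Y}\Big)\qquad(d\mid r).
\]
\end{lemma}
\begin{proof}
Let $V$ be a proper rational subspace. On the lattice \eqref{eqI} with $U=V$, we have $2Q\equiv0\pmod d$. This lattice is therefore empty for the modulus $r/d$, and
\begin{equation}\label{eqXV}
X_V/I_d(V,V)\ll Z^\ve(r/d)^2.
\end{equation}
For $V=0$ this is trivial. Taking $d=1$ shows that $X/X_U\gg YZ^{-\ve}$ for every proper $U$. If $y\in\Lambda^*$ is primitive and $U=y^\perp$, then $X/X_U=H|y|$. This gives the first assertion.

We now apply \eqref{eqalpha0}. If $V$ is proper, we use \eqref{eqXV} together with $I_d(V,U)\ge I_d(V,V)$ and $X_U\ll Z^\ve X$. If $V=U=\R^n$, we use $I_d(V,U)\ge d^4$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{profour} for $n=4$]
Put $Z=(2rH)^4$ and $Y=X/r^2$, and fix $\eta>0$. Since $Y\ll Z$, it is enough to rule out $Y\ge Z^\eta$ for large $Z$.

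Suppose that $Q$ has rank at most $3$ modulo some $p\mid r$. By Lemma \ref{lemff}(i), it vanishes modulo $p$ on a sublattice of index $p^2$. Replacing $\Lambda$ by this sublattice and $r$ by $r/p$ preserves both emptiness and $Y$. We may thus assume that the rank is $4$ modulo every $p\mid r$. As $X\ge1$, we have $\det\Lambda\le Z$.

By Lemma \ref{lemempty}, the choice $D=Y^{1/2}$ satisfies \eqref{eqD}. For $d>D$, the same lemma and \eqref{eqE} give
\[
\mathcal E(d)\ll Z^\ve(d^{-1}+Y^{-1/2})\ll Z^{-\eta/3}.
\]
Now \eqref{eqN} and \eqref{eqS} yield $w(0)=\mathcal N\gg X\vp(r)/r^2\ge Y$, a contradiction.
\end{proof}

\subsection{Five variables}
\begin{proposition}\label{profive}
Let $Q$ be an integral form in five variables, of rank at least $4$ modulo each $p\mid r$. Then
\[
m_r(Q)\ll r^{\frac12+\ve}h_r(Q)^{-\frac1{42}}.
\]
\end{proposition}
\begin{proof}
Fix $0<\eta\le\frac1{10}$, and put
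\[
h=h_r(Q),\qquad H=r^{\frac12+\eta}h^{-\frac1{42}},\qquad Z=2r.
\]
Then $r^{10/21}\le H\le r$ and $Y=H^5/r^2\ge1$. Suppose that $(\Z^5,H,r)$ is empty, and take $D=HZ^{-\ve}$. Note that $r^{1/5}Y^{-2/5}=r/H^2$. For $d\mid r$ with $d>D$, the estimate \eqref{eqE} and Lemmas \ref{lemlarge} and \ref{lemempty} give
\[
\mathcal E(d)\ll r^\ve\bigg(H^{-\frac35}+\frac r{H^2}\Big(\frac1H+\frac r{H^2h}\Big)^{\frac1{10}}\bigg)\ll r^{-\eta},
\]
where we used $1\le h\le r$. By \eqref{eqN} and \eqref{eqS}, we have $w(0)=\mathcal N\gg Y\vp(r)$ for large $r$. Hence $r$ is bounded in terms of $\eta$, which proves the proposition.
\end{proof}

Now let $Q$ be any integral form in five variables, and let $q$ be square-free and coprime to $6$. Write $q=q_1q_2$, where $q_1$ is the product of the primes $p\mid q$ modulo which $Q$ has rank at most $3$. By Lemma \ref{lemff}(i), there is a lattice $\Lambda$ with
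\begin{equation}\label{eqLambda}
q_1\Z^5\subset\Lambda\subset\Z^5,\qquad\det\Lambda=q_1^2,\qquad Q\equiv0\pmod{q_1}\ \text{ on }\Lambda.
\end{equation}

\begin{proposition}\label{prolarge}
With this notation,
\[
m_q(Q)\ll q^{\frac12+\ve}\min\Big(q_1^{-\frac1{10}},\ h_q(Q)^{-\frac1{262}}\Big).
\]
\end{proposition}
\begin{proof}
The first four vectors of a reduced basis of $\Lambda$ span a lattice of covolume $O(q_1^{8/5})$. We apply Proposition \ref{profour} to it, with $r=q_2$ and $H=m_q(Q)/2$, which we may assume is at least $1$. This gives $m_q(Q)^4\ll q^\ve q_1^{8/5}q_2^2$, the first bound.

Next, $m_q(Q)\le q_1m_{q_2}(Q)$ and $h_q(Q)\le q_1h_{q_2}(Q)$. Proposition \ref{profive} therefore gives
\[
m_q(Q)\ll q^{\frac12+\ve}q_1^{\frac{11}{21}}h_q(Q)^{-\frac1{42}}.
\]
The geometric mean of the two bounds, with weights $\frac{110}{131}$ and $\frac{21}{131}$, eliminates $q_1$.
\end{proof}

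\section{Forms of small height}\label{secsmall}
We keep the notation of Proposition \ref{prolarge}, and write $h=h_q(Q)$.

\begin{proposition}\label{prosmall}
There is an absolute constant $\eta>0$ such that $m_q(Q)\ll q^{1/2}h^{-1/22}$ whenever $h\le q^\eta$ and $q_1\le q^\eta$.
\end{proposition}

In the proof we may assume that $q$ is large.

\subsection{Lifting the congruence}
Choose $Q_0\equiv bQ\pmod q$ with $\|Q_0\|=h$. Let $\kappa$ be the greatest common divisor of the values of $Q_0$ on the lattice $\Lambda$ in \eqref{eqLambda}. Then $\kappa\le q_1^2h$, and $R=Q_0/\kappa$ is a primitive integral form on $\Lambda$.

Let $d$ be the product of the primes $p\mid q_2$ for which $R$ is a nonzero multiple of $Q$ on $\Lambda/p\Lambda$, and write $q_2=dt$. Since $R$ is primitive, a prime dividing $q_2$ but not $\kappa$ divides $d$. Thus
\[
t\le\kappa\le q^{3\eta},\qquad d\ge q^{1-4\eta}.
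\]
The form $q_1^2R(x)=R(q_1x)$ is integral on $\Z^5$. So $tq_1^3R$ vanishes modulo $tq_1$, and it is a multiple of $Q$ modulo $d$. With $\lambda=\max_{|x|=1}|R(x)|$, the definition of $h$ gives
\begin{equation}\label{eqh}
h\ll tq_1^3\lambda.
\end{equation}

Suppose first that $Q_0$ is singular or indefinite. It then has a nontrivial integer zero, by Meyer's theorem in the nonsingular case. Cassels \cite{Cas55} proved that an isotropic integral form $Q_0$ in $n$ variables has a zero with $0<|x|\ll\|Q_0\|^{(n-1)/2}$. For this $x$, the vector $tq_1x$ is a zero of $Q$ modulo $q$ of length $O(q^{6\eta})$. This is more than enough.

After a change of sign, we may therefore suppose that $R$ is positive definite. Let $\Delta$ be its Hessian determinant in a basis of $\Lambda$. Let $\nu$ be the product of the odd primes $p$ for which $R$ has rank $1$ on $\Lambda/p\Lambda$. Putting $\mu=\lambda q_1^{4/5}$, we have
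\begin{equation}\label{eqnu}
\nu^4\mid\Delta,\qquad1\le\Delta\le32\mu^5.
\end{equation}
Since $R$ has rank at least $4$ modulo the primes dividing $d$, we also have $(2\nu t,d)=1$.

\subsection{The local conditions}
\begin{lemma}\label{lemlocal}
There are a positive integer $k\ll(\nu t)^{1/2}(t\Delta)^\ve$ and a vector $x_0\in\Lambda$ with $Q(x_0)\equiv0\pmod t$ such that, for every prime $p$, the conditions
\[
R(x)=kd,\qquad\nabla R(x)\not\equiv0\pmod{p^2}
\]
have a solution $x\in x_0+t(\Lambda\otimes\Z_p)$. Here the gradient is taken in a basis of $\Lambda$.
\end{lemma}
\begin{proof}
For each $p\mid2\nu t$, primitivity gives an $x_p\in\Lambda$ with $p\nmid R(x_p)$. If $p\mid t$, we can also arrange that $p\mid Q(x_p)$. Otherwise Lemma \ref{lemff}(iii) would make $R$ a nonzero multiple of $Q$ modulo $p$, and $p$ would divide $d$.

We ask that $(k,2t\Delta)=1$, and that $kd/R(x_p)$ be a square in $\Z_p^\times$ for every $p\mid2\nu t$. The second condition prescribes the values at $k$ of the $O((t\Delta)^\ve)$ real characters modulo $8\nu t$. We remove the first condition by M\"obius inversion and apply the P\'olya--Vinogradov inequality. The number of admissible $k\le K$ is then
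\[
cK+O\big((\nu t)^{1/2}(t\Delta)^\ve\big),\qquad c\gg(t\Delta)^{-\ve}.
\]
Hence there is an admissible $k$ of the stated size.

For $p\mid2\nu t$, a unit multiple $x$ of $x_p$ solves $R(x)=kd$. The identity $x\cdot\nabla R(x)=2kd$ gives the condition on the gradient. For any other prime, $R$ has rank at least $2$ modulo $p$. If the rank is exactly $2$, then $p\mid\Delta$ and $p\nmid d$, so that $p\nmid kd$. Thus Lemma \ref{lemff}(ii) and Hensel's lemma provide a solution in all cases. Finally, we choose $x_0$ congruent modulo each $p\mid t$ to the solution found for $p$.
\end{proof}

\subsection{Proof of Proposition \ref{prosmall}}
Choose $\xi\in\R^5$ with $R(\xi)=1$ and $|\xi|=\lambda^{-1/2}$. A reduced basis of $\Lambda$ consists of vectors of length $O(q_1)$. In this basis, the coefficients of $R$ are $O(q^{3\eta})$. We apply Lemma \ref{lemrep} in these coordinates, with $M=q^{4\eta}$ and $N=kd\ge q^{1-4\eta}$. This is allowed if $\eta$ is small enough. We obtain $x\in x_0+t\Lambda$ with $R(x)=kd$ and
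\[
|x|\ll\sqrt{kd}\,\big(\lambda^{-1/2}+q_1/M\big)\ll\sqrt{kd/\lambda},
\]
since $\lambda\ll h\le q^\eta$. The vector $x$ is nonzero, and $Q(x)$ is divisible by each of $q_1$, $d$, and $t$. By Lemma \ref{lemlocal} and \eqref{eqnu},
\[
m_q(Q)^2\ll\frac{kdq_1^{4/5}}\mu\ll q\;t^{-\frac12+\ve}\,q_1^{-\frac15}\,\mu^{-\frac38+\ve}.
\]
On the other hand, \eqref{eqh} says that $h\ll tq_1^{11/5}\mu$. Since $\mu\ge\frac12$, we conclude that $m_q(Q)^2\ll qh^{-1/11}$.\qed

\section{Proof of the main theorem}\label{secend}
\subsection{Proof of Theorem \ref{thmmain}}
Put $q'=q_0/(q_0,6)$. Then $m_q(Q)\le6s\,m_{q'}(Q)$ and $h_{q_0}(Q)\le6h_{q'}(Q)$. We may therefore assume that $q$ is square-free and coprime to $6$.

Let $n=5$, and let $\eta$ be as in Proposition \ref{prosmall}. If $h_q(Q)$ and $q_1$ are both at most $q^\eta$, that proposition applies. Otherwise Proposition \ref{prolarge} gives
\[
m_q(Q)\ll q^{\frac12-\frac\eta{300}}\le q^{\frac12}h_q(Q)^{-\frac\eta{300}}.
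\]
This proves \eqref{eqmain} for $n=5$, with some exponent $\delta_5>0$.

Let $n>5$. Let $J$ run over the five-element subsets of $\{1,\dots,n\}$ containing $1$, and let $Q_J$ be the restriction of $Q$ to these variables. Put $h_*=\max_Jh_q(Q_J)$. The case $n=5$ gives
\[
m_q(Q)\ll q^{1/2}h_*^{-\delta_5}.
\]
If $h_*>q^{1/4}$, this suffices. Otherwise choose nonzero forms $R_J\equiv b_JQ_J\pmod q$ with $\|R_J\|\le h_*$. Let $u$ be the first coordinate vector, and put $c_J=R_J(u)$.

If some $c_J=0$, then $(b_J,q)u$ is a zero of $Q$ modulo $q$. Its length is at most $q^{1/4}$, because $(b_J,q)$ divides $R_J$. Suppose then that every $c_J$ is nonzero, and fix one set $J_0$. We have
\[
b_{J_0}c_JQ_J\equiv b_{J_0}Q(u)\,b_JQ_J\equiv c_{J_0}R_J\pmod q.
\]
Each coefficient of $Q$ occurs in some $Q_J$. Hence $(b_{J_0}\prod_Jc_J)Q$ is congruent to a form whose coefficients have size at most $h_*^{O(1)}$, and whose first coefficient is $c_{J_0}\prod_Jc_J\ne0$. Thus $h_q(Q)\le h_*^{O(1)}$, and the theorem follows.\qed

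\subsection{Proof of Corollary \ref{cormain}}
(i) Every class of forms modulo $p$ contains a positive definite form, so we may suppose that $p$ is large in terms of $n$ and $c$. Theorem \ref{thmmain} gives a nonzero $Q_0\equiv bQ\pmod p$ with $\|Q_0\|\ll_c1$, and then $p\nmid b$. If $Q_0$ were not definite, it would have an integer zero of size $O_c(1)$, contrary to $m_p(Q)>cp^{1/2}$. Hence one of $\pm Q_0$ is positive definite.

(ii) The sum of squares shows that the maximum is at least $p^{1/2}$. Suppose that $m_p(Q)>p^{1/2}$ with $p$ large. We apply (i), with five variables and $c=1$, to each of the forms $Q_J$. It follows that a unit multiple of $Q$ is congruent to a form whose coefficients are bounded by an absolute constant.

By Ramsey's theorem, there is therefore an absolute constant $B\ge1$, an integer, with the following property. If $n$ is large enough, then on some set of $l=16B^2$ variables, $Q$ is congruent to a unit multiple of
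\[
a|x|^2+b(x_1+\dots+x_l)^2,\qquad a,b\in\Z,\quad|a|,|b|\le B.
\]
If $b=0$, Lagrange's theorem gives a zero with $|x|^2=p$. If $a=0$, the vector $(1,-1,0,\dots,0)$ is a zero. We may thus suppose that $a\ne0$ and $b>0$.

Choose $1\le k\le2|a|$ with $kp\equiv a+b\pmod{2a}$. Choose $s\equiv1\pmod{2a}$ within $2|a|$ of $((k-\frac12\operatorname{sgn}a)p/b)^{1/2}$. Then
\[
N=\frac{kp-bs^2}a=\frac p{2|a|}+O(p^{1/2})
\]
is an odd integer, and $s^2/l+l\le N\le p$ for large $p$.

Start with a vector in $\Z^l$ whose entries differ by at most $1$ and have sum $s$. Its squared length is odd and at most $s^2/l+l$, and eight of its entries are equal. Adding $(y_1,-y_1,\dots,y_4,-y_4)$ to those entries preserves the sum and increases the squared length by $2(y_1^2+\dots+y_4^2)$. By Lagrange's theorem, we can reach the squared length $N$. Since $aN+bs^2=kp$, the resulting vector is a zero of $Q$ modulo $p$ of length at most $p^{1/2}$. This contradiction completes the proof.\qed

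\end{document}
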